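\documentclass[12pt,a4paper]{article}
\usepackage[reqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\Bt}{\widetilde{\mathcal B}}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}

\begin{document}

\title{Uniqueness of positive solutions for fractional Schr\"odinger equations with non-convex nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2016, Frank, Lenzmann and Silvestre proved that $\Ds u+u=u^p$ has a unique ground state, and asked for an extension to other nonlinearities. In this paper we prove a theorem of Serrin--Tang type for
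\[
\Ds u=g(u)\quad\text{in }\R^N,
\]
for all $N\ge2$ and $0<s<1$. The main assumption is that $tg'(t)/g(t)$ is nonincreasing where $g$ is positive. The function $g$ need not be convex, and it may decrease and become negative again. We show that there is at most one positive decaying solution up to translations, that it is non-degenerate and has Morse index one, and we determine exactly when it exists. No minimizing property or bound on the Morse index is assumed. In particular, we settle the uniqueness problem for $\Ds u+\lambda u=u^p-u^q$ for all $1<p<q$ and all $\lambda>0$, including the cubic--quintic and bistable equations, and for saturable nonlinearities.
\end{abstract}

\tableofcontents

\section{Introduction and overview of the main results}

Standing waves of the fractional Schr\"odinger equation \cite{Laskin} and stationary states of reaction--diffusion equations with L\'evy diffusion lead to the problem
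\begin{equation}\label{P}
\Ds u=g(u)\quad\text{in }\R^N,\qquad u>0,\qquad u(x)\to0\quad\text{as }|x|\to\infty,
\end{equation}
where $0<s<1$ and $g(t)=f(t)-\lambda t$ with $\lambda>0$. By a \emph{solution} of \eqref{P} we mean a continuous function satisfying the equation in the sense of distributions. Existence is understood under conditions of Berestycki--Lions type \cite{BL,BKS}. Uniqueness and non-degeneracy, on which stability theory and gluing constructions depend, are much harder.

For $s=1$ these questions are answered by ODE methods. Kwong \cite{Kwong} treated pure powers. Kwong and Zhang \cite{KZ}, McLeod \cite{McL} and Serrin and Tang \cite{ST} treated general nonlinearities, the basic condition being the monotonicity of $tg'(t)/g(t)$. This theory includes $f(t)=t^p-t^q$, and it underlies the study of the cubic--quintic equation in \cite{KOPV,LRN}. Some condition on $g$ is necessary, since uniqueness can fail for a sum of two focusing powers \cite{DDG}.

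For $0<s<1$, the results closest to ours are the following.
\begin{itemize}
\item For $f(t)=t^p$, Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS} proved uniqueness and non-degeneracy of ground states, that is, of solutions with Morse index one. The extension to other nonlinearities was posed as an open problem in \cite{FLS}.
\item Li and Song \cite{LS} obtained such an extension for two classes of convex $f$: sums of powers under conditions on the exponents, and $t^p\log(1+t^\delta)$. See also \cite{BDG} for perturbations of a power and \cite{APZ} for $t\log t$. These results also concern ground states.
\item Uniqueness among all positive solutions is known in dimension $N=1$ for $f(t)=t^2$ \cite{AT,FW} and, by recent work of Jiang, Zeng and Zhou \cite{JZZ}, for a class of $f$ with $f(t)/t$ increasing.
\end{itemize}
The method of \cite{FLS,LS} uses an oscillation theorem for the second radial eigenfunction of $\Ds-g'(u)$. It therefore needs two assumptions: the Morse index of $u$ must be one, and the potential must be radially increasing, which means that $g$ is convex on the range of $u$. Convexity fails for competing powers, for bistable reactions and for saturable media.

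In this paper we remove both assumptions. Our hypotheses are the following.
\begin{itemize}
\item[$(g_1)$] $g\in C^1([0,\infty))\cap C^2((0,\infty))$, $g(0)=0$ and $g'(0)=-\lambda<0$. There are $0<b<c\le\infty$ such that $g<0$ on $(0,b)$, $g>0$ on $(b,c)$ and $g\le0$ on $[c,\infty)$.
\item[$(g_2)$] $tg'(t)\ge g(t)$ on $(0,b)$, and $\eta(t):=tg'(t)/g(t)$ is nonincreasing on $(b,c)$.
\item[$(g_3)$] $g''(t)\le0$ at every $t\in(b,c)$ with $g'(t)<0$.
\end{itemize}
The monotonicity of $\eta$ is the Serrin--Tang condition. The inequality on $(0,b)$ and $(g_3)$ are additional to it. None of the hypotheses involves $N$ or $s$. Write $G(t)=\int_0^tg$ and $p_s=(N+2s)/(N-2s)$. Our main results are as follows.

\begin{theorem}[Uniqueness]\label{thm:unique}
Let $N\ge2$ and $0<s<1$, and assume $(g_1)$--$(g_3)$. Then \eqref{P} has at most one solution up to translations. It has one if and only if $G(\xi)>0$ for some $\xi>0$ and either $c<\infty$ or $\lim_{t\to\infty}\eta(t)<p_s$.
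\end{theorem}

\begin{theorem}[Non-degeneracy]\label{thm:nondeg}
Let $N\ge2$ and $0<s<1$, and assume $(g_1)$--$(g_3)$. Then every solution of \eqref{P} has Morse index one and is non-degenerate.
\end{theorem}

The principal application is to competing powers. There is no restriction on the exponents, and both may be supercritical.

\begin{theorem}\label{thm:double}
Let $N\ge2$, $0<s<1$, $1<p<q$ and $\lambda>0$, and let $g(t)=t^p-t^q-\lambda t$. Set
\[
\lambda_*=\max_{t>0}\Big(\frac{2t^{p-1}}{p+1}-\frac{2t^{q-1}}{q+1}\Big).
\]
If $\lambda<\lambda_*$, then \eqref{P} has exactly one solution up to translations, and it is non-degenerate with Morse index one. If $\lambda\ge\lambda_*$, there is no solution.
\end{theorem}

For the cubic--quintic equation, $\lambda_*=3/16$. After scaling, the case $(p,q)=(2,3)$ gives the same conclusions for the bistable equation $\Ds u=u(u-a)(1-u)$ with $0<a<1/2$. The next result concerns focusing nonlinearities.

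\begin{theorem}\label{thm:focus}
Let $N\ge2$ and $0<s<1$. Let $f\in C^1([0,\infty))\cap C^2((0,\infty))$ be positive on $(0,\infty)$, with $f(0)=f'(0)=0$. Suppose that $tf'(t)/f(t)$ is nonincreasing, with limit $p_\infty\ge1$ at infinity, and let $g(t)=f(t)-\lambda t$ with $\lambda>0$. Then \eqref{P} has a solution if and only if $p_\infty<p_s$ and $\lambda<\lim_{t\to\infty}f(t)/t$. The solution is unique up to translations, non-degenerate, and has Morse index one.
\end{theorem}

This covers the saturable nonlinearities $t^3/(1+t^2)$ and $t(1-e^{-t^2})$. It also covers $t^p$ and $t^p\log(1+t^\delta)$, for which it extends the results of \cite{FLS,LS} with $N\ge2$ from ground states to all positive solutions. We do not treat $N=1$.

\bigskip
{\bf Sketch of Main Ideas.}
We use neither the extension to a half-space nor an oscillation theorem. We show directly that the linearized operator is positive on the radial functions with zero integral over a suitable ball. The proof has three parts.

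First, we describe a function inside the ball by its deviation from a weighted ball average, and outside the ball by its negative. In these variables the quadratic form, after a nonnegative term has been subtracted, satisfies the Beurling--Deny criterion. This is true for any convexity pattern of $g$, so it suffices to find one positive supersolution.

Second, we prove a lower bound for Kwong's function $-ru'/u$. It comes from two touching arguments, one in $\R^N$ and one in $\R^{N+2}$, and it shows that the candidate $ru'+\beta u$ has the required sign.

Third, this candidate may fail to be a supersolution near the origin if $g'(u)<0$ there. We add an explicit correction supported in that region. To verify it, we use an isometry between the spherical harmonic sectors of degrees $0$ and $2$, and compare the latter with degree $1$, where $u'$ is in the kernel.

Uniqueness then follows by a gradient flow argument, without continuation in a parameter. The use of the test functions $u$ and $ru'$ goes back to \cite{Kwong,FL}. The use of ball averages was suggested by the second variation along the height interpolation of Delgadino, Yan and Yao \cite{DYY} (see also \cite{DV,JZZ}) and by the radial transport argument of \cite{CCH}.

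\bigskip
{\bf Plan of the Paper.}
Section \ref{sec:pre} collects facts about radial kernels and solutions. Theorem \ref{thm:nondeg} is proved in Section \ref{sec:nondeg}, Theorem \ref{thm:unique} in Section \ref{sec:unique}, and Theorems \ref{thm:double} and \ref{thm:focus} in Section \ref{sec:ex}.

\bigskip
{\bf Notation and Conventions.}
We fix $N\ge2$ and $0<s<1$, and put $\kappa=(N-2s)/2>0$. We write $a_\pm=\max\{\pm a,0\}$. Radial functions are identified with functions of $r=|x|$. They are integrated with respect to $dv$, where $v=r^N$; this is Lebesgue measure divided by $|B_1|$. Set
\[
\langle\phi,\chi\rangle=\int_0^\infty\phi\chi\,dv,\qquad
\E(\phi,\chi)=\langle(-\Delta)^{s/2}\phi,(-\Delta)^{s/2}\chi\rangle,\qquad X=H^s_{\rm rad}(\R^N).
\]
The mass function of $\phi$, its ball average and its deviation from that average are
\[
m_\phi(r)=\int_0^r\phi\,dv,\qquad \bar\phi=\frac{m_\phi}{v},\qquad Y\phi=\bar\phi-\phi=-\frac rN\,\bar\phi\,'.
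\]

\section{Preliminaries}\label{sec:pre}

\subsection{Radial kernels and ball averages}

Let $\E_\ell$ be the form of $\Ds$ on functions $\phi(r)S(x/r)$, where $S$ is a spherical harmonic of degree $\ell$ with mean square one. Thus $\E_0=\E$. Since $N>2s$, Hardy's inequality shows that each $\E_\ell$ has domain $X$, with an equivalent norm. Also $C_c^\infty(0,\infty)$ is dense in $X$, and nonnegative functions can be approximated by nonnegative ones. By Bochner's relation, the substitution $\phi\mapsto r^{-\ell}\phi$ turns the operator in the sector $\ell$ into the radial fractional Laplacian of $\R^{N+2\ell}$.

There are symmetric kernels $K_\ell>0$ such that $\E_\ell(\phi,\chi)=-\iint K_\ell\,\phi\chi\,dv\,dv$ when the supports of $\phi$ and $\chi$ are a positive distance apart. We write $\K\phi(r)=\int K_0(r,\rho)\phi(\rho)\,dv(\rho)$ for $r$ outside the support of $\phi$.

\begin{lemma}\label{lem:kernel}
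(i) There is $C=C(N,s)>0$ such that, for $r<\rho$,
\begin{equation}\label{series}
K_\ell(r,\rho)=C\rho^{-N-2s}\sum_{j\ge0}\frac{\Gamma(\frac N2+\ell+j+s)}{\Gamma(\frac N2+\ell+j)}\,\frac{(1+s)_j}{j!}\Big(\frac r\rho\Big)^{2j+\ell}.
\end{equation}
In particular, $K_0(r,\rho)$ is strictly increasing in $r\in(0,\rho)$.

(ii) For $r<\rho$,
\begin{equation}\label{K12}
rK_1(r,\rho)=\rho K_2(r,\rho)-2s\rho\int_\rho^\infty K_2(r,\sigma)\frac{d\sigma}{\sigma}.
\end{equation}

(iii) $K_1\ge K_2$, and $\E_2(\phi,\chi)-\E_1(\phi,\chi)=\iint(K_1-K_2)\phi\chi\,dv\,dv$ for all nonnegative $\phi,\chi\in X$.
\end{lemma}

\begin{proof}
In $\R^d$, the operator $\Ds$ has kernel $c_{d,s}|x-y|^{-d-2s}$, where
\[
c_{d,s}|\mathbb S^{d-1}|=\frac{2s4^s\,\Gamma(\frac d2+s)}{\Gamma(1-s)\Gamma(\frac d2)}.
\]
The mean of $|x-y|^{-d-2s}$ over $|y|=\rho>r=|x|$ is $\rho^{-d-2s}\,{}_2F_1(\frac d2+s,1+s;\frac d2;r^2/\rho^2)$. Taking $d=N+2\ell$ gives (i).

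The right side of \eqref{K12} multiplies the $j$th term of $\rho K_2$ by $(N+2j+2)/(N+2j+2+2s)$. The result is the $j$th term of $rK_1$. This proves (ii).

The heat kernel of $-\Delta$ in the sector $\ell$ is
\[
p_\ell(\tau;r,\rho)=\frac{(r\rho)^{1-N/2}}{2N\tau}e^{-(r^2+\rho^2)/4\tau}I_{\frac N2-1+\ell}\Big(\frac{r\rho}{2\tau}\Big),
\]
and it decreases with $\ell$. With $c_s=s/\Gamma(1-s)$, subordination gives $K_\ell=c_s\int_0^\infty p_\ell\,\tau^{-1-s}d\tau$ and
\[
\E_\ell(\phi,\chi)=c_s\int_0^\infty\Big(\langle\phi,\chi\rangle-\iint p_\ell\,\phi\chi\,dv\,dv\Big)\tau^{-1-s}d\tau .
\]
Now (iii) follows from Tonelli's theorem.
\end{proof}

That $Y$ is unitary on $L^2$ is classical \cite{BHS}. We need its action on the energy.

\begin{lemma}\label{lem:Y}
The map $Y$ is unitary on $L^2(dv)$ and is an isomorphism of $X$. Its inverse is $Y^{-1}y(r)=\int_r^\infty y\,dv/v-y(r)$, and
\[
\E(\phi,\chi)=\E_2(Y\phi,Y\chi).
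\]
If $V\in C^1([0,\infty))$ and $\bar\chi$ has bounded support, then
\begin{equation}\label{YV}
\int V\phi\chi\,dv=\int V\,Y\phi\,Y\chi\,dv-\int v\,\bar\phi\bar\chi\,V'\,dr .
\end{equation}
\end{lemma}

\begin{proof}
If $-\Delta\Phi=\phi$ with $\Phi$ radial, then $\Phi'=-r\bar\phi/N$ and $\Phi''-\Phi'/r=Y\phi$. Hence
\[
\partial_1\partial_2(-\Delta)^{-1}\phi=\frac{x_1x_2}{r^2}\,Y\phi .
\]
The Fourier multiplier on the left is $-\xi_1\xi_2/|\xi|^2$. It maps the radial functions onto the sector of $x_1x_2/r^2$. It multiplies both the squared $L^2$ norm and the energy by the spherical mean of $(x_1x_2/r^2)^2$. This proves the assertions on $Y$ and $\E$. The formula for $Y^{-1}$ follows from $Y\phi=-v\,d\bar\phi/dv$. Finally, $\phi\chi-Y\phi\,Y\chi=d(v\bar\phi\bar\chi)/dv$, which gives \eqref{YV}.
\end{proof}

We say that a radial function $\zeta$ has \emph{nonpositive tails} in $B_R\subset\R^d$ if $\int_{r<|x|<R}\zeta\,dx\le0$ for all $r\in[0,R)$. The layer cake formula then gives
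\begin{equation}\label{tails}
\int_{B_R}P\zeta\,dx\le0\quad\text{if }P\ge0\text{ is radially nondecreasing and }P\zeta\in L^1(B_R).
\end{equation}

\begin{lemma}[Touching lemma]\label{lem:touch}
Let $d\ge2$, and let $\zeta,\phi\in C^{1,s}_{\rm loc}(\R^d)$ be bounded and radial, with $\phi>0$. Let $\mathcal L=\Ds+V$ with $V$ radial and continuous. Suppose that $\zeta(R)=0$, that $\zeta\le0$ on $[R-\varepsilon,\infty)$ for some $\varepsilon>0$, that $\zeta\not\equiv0$ on $(R,\infty)$, and that $\zeta$ has nonpositive tails in $B=B_R$. Then
\[
\mathcal L\zeta(R)>0\qquad\text{and}\qquad\int_B(\phi\,\mathcal L\zeta-\zeta\,\mathcal L\phi)\,dx<\mathcal L\zeta(R)\int_B\phi\,dx .
\]
\end{lemma}

\begin{proof}
Let $J(x,y)$ be the kernel of $\Ds$ in $\R^d$, averaged over rotations of $y$. By Lemma \ref{lem:kernel}(i) in dimension $d$, it is strictly increasing in $|x|$ for $|x|<|y|$. Since $|\zeta(r)|\le C|r-R|^{1+s}$, all integrals below converge absolutely. Fix $x_0$ with $|x_0|=R$. By \eqref{tails},
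\[
\mathcal L\zeta(R)=-\int_{\R^d}J(x_0,y)\zeta(y)\,dy\ge\int_{B^c}J(x_0,y)|\zeta(y)|\,dy>0 .
\]
In the double integral for $\int_B(\phi\mathcal L\zeta-\zeta\mathcal L\phi)$, the part over $B\times B$ vanishes by antisymmetry. What remains is
\[
\int_B\zeta(x)\int_{B^c}J(x,y)\phi(y)\,dy\,dx+\int_{B^c}|\zeta(y)|\int_BJ(x,y)\phi(x)\,dx\,dy .
\]
The first term is nonpositive by \eqref{tails}. The second is strictly less than $\int_B\phi\cdot\int_{B^c}J(x_0,y)|\zeta(y)|\,dy$.
\end{proof}

\subsection{Properties of the positive solutions}

\begin{proposition}\label{prop:basic}
Assume $(g_1)$, and let $u$ solve \eqref{P}. After a translation, $u$ is radial and belongs to $H^{1+2s}\cap C^{2,s}_{\rm loc}$, and $M:=u(0)\in(b,c)$. The function $\psi=-u'/r$ is positive and bounded, belongs to $C^{1,s}_{\rm loc}(\R^{N+2})$, and satisfies $\Ds\psi=g'(u)\psi$ in $\R^{N+2}$. Moreover, $u=O(r^{-N-2s})$ and
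\begin{equation}\label{thetainf}
\theta(r):=-\frac{ru'(r)}{u(r)}\to N+2s\qquad\text{as }r\to\infty .
\end{equation}
\end{proposition}

\begin{proof}
The function $g(u)+\lambda u/2$ is bounded, and it is nonpositive outside a ball. The kernel of $(\Ds+\lambda/2)^{-1}$ is positive, integrable and $O(|x|^{-N-2s})$ \cite[Appendix C]{FLS}. Hence $u=O(|x|^{-N-2s})$. Bootstrapping and Schauder estimates \cite{Sil} give the regularity of $u$. Since $g$ is locally Lipschitz and decreasing near $0$, the moving plane method shows that $u$ is radially decreasing about a point \cite{JW,CL}. At the maximum, $g(M)=\Ds u(0)>0$, so $b<M<c$.

Differentiating the equation and using Bochner's relation gives the equation for $\psi\in L^2(\R^{N+2})$. We now use \cite[Lemma C.2]{FLS}: if $W$ is bounded and tends to zero, and $\phi\in L^2(\R^d)$ solves $(\Ds+\lambda)\phi=W\phi$, then $\phi$ is bounded and $|x|^{d+2s}\phi(x)$ tends to a positive multiple of $\int W\phi$. Schauder estimates and the strong maximum principle give the stated properties of $\psi$. Also $r^{N+2s}u$ and $r^{N+2+2s}\psi$ have limits. The first limit is positive, because $\int(g(u)+\lambda u)=\lambda\int u>0$. L'H\^opital's rule gives \eqref{thetainf}.
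\end{proof}

\subsection{The linearized operator}

\begin{definition}
Let $u$ solve \eqref{P}, and let $L=\Ds-g'(u)$ on $L^2(\R^N)$. The Morse index of $u$ is the number of negative eigenvalues of $L$, counted with multiplicity. We call $u$ non-degenerate if $\ker L=\operatorname{span}\{\partial_1u,\dots,\partial_Nu\}$.
\end{definition}

The essential spectrum of $L$ is $[\lambda,\infty)$. We write $\B_\ell(\phi,\chi)=\E_\ell(\phi,\chi)-\langle g'(u)\phi,\chi\rangle$ and $\B=\B_0$. For $\beta\in\R$, put
\[
Q(t)=tg'(t)-g(t),\qquad h_\beta=2sg-\beta Q,\qquad z_\beta=ru'+\beta u=(\beta-\theta)u .
\]
Scaling gives $z_\beta\in H^{2s}$ and
\begin{equation}\label{Lz}
Lu=-Q(u),\qquad Lz_\beta=h_\beta(u).
\end{equation}
Testing the equation with $z_0$ gives the Pohozaev identity, and with it a negative direction for $\B$:
\begin{equation}\label{Poh}
N\int G(u)\,dv=\kappa\,\E(u,u)=-\E(u,z_0),\qquad \B(z_0,z_0)=-2s\kappa\,\E(u,u)<0 .
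\end{equation}
Special conformal transformations give one more identity.

\begin{lemma}\label{lem:conf}
In $\R^{N+2}$ we have $(\Ds-g'(u))z_{2\kappa}=2h_\kappa(u)$.
\end{lemma}

\begin{proof}
Let $\varrho=|\xi|$. In $\R^N$, the Fourier transforms of $z_{2\kappa}$ and of $\phi:=(r\partial_r+N+2s)g(u)$ are $-(\varrho\hat u'+2s\hat u)$ and $-\varrho^{1+2s}\hat u'$. The functions $x_1z_{2\kappa}$ and $x_1\phi$ lie in $L^2$, and
\[
\varrho^{2s}(\varrho\hat u'+2s\hat u)'=(\varrho^{1+2s}\hat u')'.
\]
Hence $\Ds(x_1z_{2\kappa})=x_1\phi$, that is, $\Ds z_{2\kappa}=\phi$ in $\R^{N+2}$. Finally, $\phi-g'(u)z_{2\kappa}=(N+2s)g(u)-2\kappa ug'(u)=2h_\kappa(u)$.
\end{proof}

\section{Non-degeneracy of the positive solutions: proof of Theorem \ref{thm:nondeg}}\label{sec:nondeg}

Throughout this section we assume $(g_1)$--$(g_3)$, and $u$ is a radial solution of \eqref{P}.

\subsection{Non-degeneracy in the non-radial sector}

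\begin{lemma}\label{lem:nonrad}
On the orthogonal complement of the radial functions, $L\ge0$ and the kernel of $L$ is spanned by $\partial_1u,\dots,\partial_Nu$.
\end{lemma}

\begin{proof}
This is the argument of \cite{FLS}, which does not use monotonicity of the potential. We have $\B_1(u',\cdot)=0$ and $u'<0$. By the Perron--Frobenius property, $0$ is the lowest eigenvalue in the sector $\ell=1$ and is simple. For $\ell\ge2$ we have $\E_\ell>\E_1$ as quadratic forms; see \cite[Lemmas C.4 and C.5]{FLS}.
\end{proof}

\subsection{The nonlinearity along the solution}

Since $u'<0$, we may regard functions of $r$ as functions of $t=u(r)\in(0,M]$. We do so in all integrals with respect to $t$ or $\tau$. Put
\[
m=m_u,\qquad n=m-vu=\int_0^r\rho^N|u'(\rho)|\,d\rho=\int_t^Mv\,d\tau .
\]
Then $m_{r|u'|}=Nn$, and $n$ is a convex decreasing function of $t$. Integration by parts gives, for $h\in C^1$,
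\begin{equation}\label{parts}
\int_0^rh(u)\phi\,dv=h(t)\,m_\phi(r)+\int_t^Mm_\phi\,h'\,d\tau .
\end{equation}

Since $\eta$ is monotone and $\log g\to-\infty$ as $t\downarrow b$, we have $\eta(b+)=+\infty$. Define
\[
t_*=\sup\{t\in(b,M]:g'(t)\ge0\},\qquad u(r_*)=t_*,\qquad n_*=n(r_*),\qquad u(r_b)=b .
\]
Then $g'\ge0$ on $(b,t_*]$, while $g'<0$ and $g''\le0$ on $(t_*,M]$. We call $B_{r_*}$ the \emph{core}. If it is nonempty, then $g'(t_*)=0$. If it is empty, then $n_*=0$.

\begin{lemma}\label{lem:h}
Let $\beta>0$.

(i) $h_\beta<0$ on $(0,b)$ and $h_\beta(b)\le0$. On $(b,M]$, the function $h_\beta/g=2s-\beta(\eta-1)$ is nondecreasing.

(ii) If $b<t\le t_*$ and $h_\beta(t)\ge0$, then $\beta\tau g''_+(\tau)\le2sg'(\tau)$ for $\tau\in[t,t_*]$. In particular, $h_\beta'=2sg'-\beta\tau g''\ge0$ there.

(iii) $\displaystyle\int_{t_*}^Mn\,h_\kappa'\,d\tau\ge-s\,n_*g(t_*)$.

(iv) If $b<t\le t_*$ and $h_\kappa(t)\ge0$, then
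\[
\int_t^Mv\,h_\kappa\,d\tau\ge\frac N2n_*g(t_*)+(n(t)-n_*)h_\kappa(t).
\]
\end{lemma}

\begin{proof}
Part (i) is immediate from $(g_1)$ and $(g_2)$. The inequality $\eta'\le0$ reads $\tau g''\le(\eta-1)g'$. On $[t,t_*]$ we have $\beta(\eta-1)\le2s$ and $g'\ge0$. This gives (ii).

For (iii), we may assume $t_*<M$. On $[t_*,M]$ we have $h_\kappa'\ge-2s|g'|$, and $|g'|$ is nondecreasing. By convexity, $n\le n_*(M-\tau)/(M-t_*)$. Chebyshev's integral inequality gives
\[
\int_{t_*}^Mn|g'|\,d\tau\le\frac{n_*}2\int_{t_*}^M|g'|\,d\tau\le\frac{n_*}2g(t_*).
\]

Since $n_*h_\kappa(t_*)=(2s+\kappa)n_*g(t_*)$ and $s+\kappa=N/2$, part (iii) yields
\[
\int_{t_*}^Mv\,h_\kappa\,d\tau=n_*h_\kappa(t_*)+\int_{t_*}^Mn\,h_\kappa'\,d\tau\ge\frac N2n_*g(t_*).
\]
On $[t,t_*]$ we have $h_\kappa\ge h_\kappa(t)$ by (ii). This proves (iv).
\end{proof}

\subsection{A lower bound for $-ru'/u$}

Define the continuous function
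\[
\Theta(r)=\frac{N(n(r)-n_*)_+}{m(r)}\in[0,N),\qquad\Theta(0)=0 .
\]
It vanishes on $[0,r_*]$. For $r>r_*$ we have $\Theta m=\int_{r_*}^r\theta u\,dv$, so $\Theta'$ has the sign of $\theta-\Theta$.

\begin{proposition}\label{prop:theta}
We have $\theta(r)\ge\Theta(\rho)$ whenever $0<\rho\le r$.
\end{proposition}

\begin{proof}
Suppose that $\theta(r)<\Theta(\rho)$ for some $\rho\le r$. Replacing $\rho$ by a maximum point of $\Theta$ on $[0,\rho]$, we may assume that $\Theta\le\Theta(\rho)$ on $[0,\rho]$. Then $\rho>r_*$ and $\theta(\rho)\ge\Theta(\rho)$. By \eqref{thetainf}, the number
\[
\beta:=\inf_{[\rho,\infty)}\theta<\Theta(\rho)<N
\]
is attained at some $r_1>\rho$, and $\beta>0$. Thus $z_\beta\le0$ on $[\rho,\infty)$ and $z_\beta(r_1)=0$. For $0\le r<\rho$,
\[
\int_r^\rho\theta u\,dv\ge\Theta(\rho)m(\rho)-\Theta(r)m(r)\ge\beta\big(m(\rho)-m(r)\big).
\]
So $z_\beta$ has nonpositive tails in $B_\rho$, and hence in $B_{r_1}$. Also
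\begin{equation}\label{bm}
\beta m(r_1)\le N(n(r_1)-n_*).
\end{equation}

\smallskip
{\bf Step 1.} \emph{With $t_1=u(r_1)$, we have $b<t_1<t_*$, $h_{2\kappa}(t_1)<0$ and $\beta<2\kappa$.}

Apply Lemma \ref{lem:touch} in $\R^N$ to $\zeta=z_\beta$, $\phi=u$ and $R=r_1$. It gives $h_\beta(t_1)>0$, so $t_1>b$. By \eqref{Lz}, it also gives
\[
I:=\int_0^{r_1}\big(2sug(u)-r|u'|Q(u)\big)\,dv-m(r_1)h_\beta(t_1)<0 .
\]
We use \eqref{parts} with $\phi=1$, the relation $r|u'|\,dv=Nv|u'|\,dr$, and the identity $2s(\tau g)'-NQ=2h_\kappa$. With $m,n,g,Q$ evaluated at $t_1$, we obtain
\[
I=2\int_{t_1}^Mv\,h_\kappa\,d\tau-2s\,ng+\beta mQ .
\]
Suppose that $h_{2\kappa}(t_1)\ge0$. Since $2h_\kappa=2sg+h_{2\kappa}$, Lemma \ref{lem:h}(iv) applies. As $g(t_1)\le g(t_*)$, it gives
\[
I\ge n_*\big(Ng(t_*)-2sg\big)+(n-n_*)h_{2\kappa}+\beta mQ\ge(n-n_*)h_{2\kappa}+\beta mQ .
\]
If $Q(t_1)\ge0$, the right side is nonnegative. If $Q(t_1)<0$, then by \eqref{bm} it is at least
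\[
(n-n_*)(h_{2\kappa}+NQ)=2s(n-n_*)\,t_1g'(t_1)\ge0 .
\]
Both cases contradict $I<0$. Hence $h_{2\kappa}(t_1)<0<h_\beta(t_1)$. Since $g(t_1)>0$, this forces $Q(t_1)>0$ and $\beta<2\kappa$.

\smallskip
{\bf Step 2.} \emph{A contradiction in $\R^{N+2}$.}

The function $z_{2\kappa}/\psi=r^2(2\kappa/\theta-1)$ tends to $-\infty$. Let $A$ be its maximum on $[r_1,\infty)$, attained at $r_2\ge r_1$, and put $\zeta=z_{2\kappa}-A\psi$. Since $A\ge r_1^2(2\kappa/\beta-1)>0$,
\[
\zeta\le z_{2\kappa}-\Big(\frac{2\kappa}\beta-1\Big)r^2\psi=\frac{2\kappa}{\beta}z_\beta\qquad\text{on }[0,r_1].
\]
Thus $\zeta\le0$ on $[\rho,\infty)$ and $\zeta(r_2)=0$. By \eqref{tails} with $P=r^2$ on an annulus and $P=0$ inside it, $\zeta$ has nonpositive tails in $B_{r_2}\subset\R^{N+2}$.

Apply Lemma \ref{lem:touch} in $\R^{N+2}$ with $\phi=\psi$ and $R=r_2$, and use Lemma \ref{lem:conf}. Since $\psi r^{N+1}=v|u'|$, we obtain, with $t_2=u(r_2)$,
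\[
h_\kappa(t_2)>0\qquad\text{and}\qquad\int_{t_2}^Mv\,h_\kappa\,d\tau<n(t_2)h_\kappa(t_2).
\]
So $b<t_2\le t_1$, and Lemma \ref{lem:h}(iv) gives $\frac N2n_*g(t_*)<n_*h_\kappa(t_2)$. On the other hand, $h_{2\kappa}(t_2)<0$ by Step 1 and Lemma \ref{lem:h}(i). Hence $h_\kappa(t_2)<sg(t_2)\le\frac N2g(t_*)$. This is a contradiction, whether or not $n_*=0$.
\end{proof}

\subsection{A quadratic form with the Beurling--Deny property}

The function $2s-\Theta(r)(\eta(u(r))-1)$ equals $2s$ at $r_*$ and tends to $-\infty$ as $r\uparrow r_b$. Fix a zero $r_0\in(r_*,r_b)$ of this function. From now on,
\[
t_0=u(r_0),\qquad\beta=\Theta(r_0)>0,\qquad X_0=\{w\in X:m_w(r_0)=0\}.
\]
Then $h_\beta(t_0)=0$, and Lemma \ref{lem:h} gives
\begin{equation}\label{hsign}
h_\beta\le0\ \text{ on }(0,t_0],\qquad h_\beta<0\ \text{ on }(0,b),\qquad \beta tg''_+\le2sg'\ \text{ on }[t_0,t_*].
\end{equation}
Our aim is to prove that $\B$ is positive on $X_0$. We work with the smaller form
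\begin{equation}\label{Bt}
\Bt(\phi,\chi)=\B(\phi,\chi)-\int_{t_0}^M\frac{m_\phi m_\chi}{m}\,tg''_-\,dt .
\end{equation}
By \eqref{Lz}, \eqref{parts} and $Q'=tg''$,
\begin{equation}\label{Buw}
\Bt(u,w)=-\int_{t_0}^Mm_w\,tg''_+\,dt\qquad\text{if }w\in X_0\text{ is supported in }[0,r_0].
\end{equation}

For $w\in X_0$, define
\[
Tw=\frac{m_w}{m}\,u\,\mathbf 1_{B_{r_0}}-w .
\]
If $a=Tw$, then $d(m_w/m)=-a\,dv/m$ on $(0,r_0)$. Hence $w$ is recovered from $a$ by
\begin{equation}\label{Tinv}
w=ku-a,\qquad k(r)=\int_{\min\{r,r_0\}}^{r_0}\frac{a}{m}\,dv,\qquad m_w=km\ \text{ on }(0,r_0].
\end{equation}

The map $T:X_0\to X$ is an isomorphism, and $\|Tw\|_{L^2}$ is comparable to $\|w\|_{L^2}$. Indeed, $\bar w=w+Yw$ lies in $X$, is locally $H^1$ away from the origin and vanishes at $r_0$, while $u/\bar u$ is locally Lipschitz. So $T$ is bounded. For the inverse, split $a$ by a smooth cutoff. If $a$ is supported in $[0,r_0/2]$, then $k=(1+Y^{-1})(a/\bar u)$. If $a$ is supported in $[r_0/4,\infty)$, then $\|k\|_{H^1}\le C\|a\|_{L^2}$.

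Set $\C(a,\tilde a)=\Bt(T^{-1}a,T^{-1}\tilde a)$ for $a,\tilde a\in X$. The integral in \eqref{Bt} has the form $\int_0^{r_0}W\bar\phi\bar\chi\,dv$ with $W$ bounded, and $g'(u)+\lambda\to0$ at infinity. Therefore $\C(a,a)$ is the square of an equivalent norm on $X$ plus a weakly continuous form, and $\C(a,a)\ge-C\|a\|_{L^2}^2$.

\begin{lemma}\label{lem:BD}
(i) $\C(a_+,a_-)\le0$ for every $a\in X$.

(ii) If $a,\tilde a\in X$ are nonnegative and nonzero, with $\operatorname{supp}a\subset[0,\rho)$ and $\operatorname{supp}\tilde a\subset(\rho,\infty)$ for some $\rho>r_0$, then $\C(a,\tilde a)<0$.
\end{lemma}

\begin{proof}
Let $a,\tilde a\ge0$ have supports in $[0,\rho)$ and $(\rho,\infty)$, for some $\rho>0$. Let $w=ku-a$ and $\tilde w=\tilde ku-\tilde a$ be as in \eqref{Tinv}.

Suppose that $\rho>r_0$. Then $\tilde w=-\tilde a$, so $\C(a,\tilde a)=\int_0^\rho w\,\K\tilde a\,dv$. By \eqref{Tinv}, $w$ has nonpositive tails in $B_\rho$, and they are not all zero if $a\ne0$. If $\tilde a\neq0$, then $\K\tilde a$ is positive and strictly increasing on $(0,\rho)$. This proves (ii).

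Suppose that $\rho\le r_0$. Then $w$ is supported in $[0,\rho)$, with $m_w\ge0$ and $m_w(\rho)=0$, so it has nonpositive tails in $B_\rho$. Let $k_0=\tilde k(0)\ge0$. Then $\tilde w=k_0u-\phi$, where $\phi=(k_0-\tilde k)u+\tilde a$ is nonnegative and supported in $(\rho,\infty)$. By \eqref{Buw} and \eqref{tails},
\[
\C(a,\tilde a)=k_0\Bt(u,w)+\int_0^\rho w\,\K\phi\,dv\le0 .
\]

Now let $a\in C_c^\infty(0,\infty)$ and $\varepsilon>0$. The functions $(a-\varepsilon)_+$ and $(-a-\varepsilon)_+$ have disjoint compact supports. Each is therefore a finite sum of nonnegative pieces, such that any piece of the one is separated from any piece of the other by some radius $\rho$. By bilinearity, and letting $\varepsilon\to0$, we obtain (i) for such $a$. Equivalently, $\C(|a|,|a|)\le\C(a,a)$. This inequality extends to $X$ by density and weak lower semicontinuity.
\end{proof}

The form has a simpler expression on the core. Let $\phi\in X$, and let $w\in X_0$ be supported in $[0,r_*]$. Then $\bar w$ and $Yw$ are also supported there. Since $g''\le0$ on the core, Lemma \ref{lem:Y} gives
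\begin{equation}\label{core}
\Bt(\phi,w)=\B_2(Y\phi,Yw)+\int_{t_*}^Mv\,\bar\phi\bar w\Big(1-\frac t{\bar u}\Big)|g''|\,dt .
\end{equation}
As $\bar u\ge u$ and $g'(u)\le0$ on the core, it follows that
\begin{equation}\label{corepos}
\Bt(w,w)\ge\E_2(Yw,Yw)=\E(w,w)\qquad\text{for such }w.
\end{equation}

\subsection{Construction of a supersolution}

If the core is empty, put $e=0$. Otherwise put $e=e_1+e_2+e_3$, where
\[
e_1=2s(u-t_*)_+,\qquad e_2=Y^{-1}\big[(r_*-r)_+|u'|\big],\qquad e_3=A_*(r_*^2-r^2)_+^s,
\]
and $A_*>0$ is chosen so that $\int e_3\,dv=2\kappa n_*$. These functions belong to $X$ and are supported in $[0,r_*]$. We have $\int e_1\,dv=2sn_*$, $\bar e_2\ge0$ and $\int e_2\,dv=0$. Hence
\begin{equation}\label{me}
m_e(r)=Nn_*\qquad\text{for }r\ge r_* .
\end{equation}
The next two lemmas describe the effect of $e$ outside and inside the core.

\begin{lemma}\label{lem:out}
We have $\K e(\rho)\ge0$ for every $\rho>r_*$.
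\end{lemma}

\begin{proof}
We may assume that $r_*>0$. Let $F_\gamma(y)={}_2F_1(\frac N2+s,1+s;\frac N2+\gamma;y)$. For $y\in[0,1)$ this is positive, increasing in $y$ and decreasing in $\gamma\ge0$. By \eqref{series}, $K_0(r,\rho)$ is a positive multiple of $P(r)=F_0(r^2/\rho^2)$. Termwise integration gives
\[
\bar P(r)=F_1(r^2/\rho^2),\qquad\int Pe_3\,dv=2\kappa n_*F_{1+s}(r_*^2/\rho^2).
\]
Next, $\int Pe_1\,dv=2s\int_0^{r_*}r^N|u'|\bar P\,dr$. Since $Y$ is unitary and $YP=-r\bar P'/N$, we also have $\int Pe_2\,dv=-\int_0^{r_*}r^N|u'|(r_*-r)\bar P'\,dr$. Therefore
\begin{equation}\label{Pe}
\int Pe\,dv=\int_0^{r_*}r^N|u'|\Big[2s\bar P-(r_*-r)\bar P'+2\kappa F_{1+s}(r_*^2/\rho^2)\Big]dr .
\end{equation}
Put $y=r^2/\rho^2$. Since $2r(r_*-r)\le\rho^2-r^2$, we have $(r_*-r)\bar P'\le(1-y)F_1'(y)$. Comparing coefficients gives the contiguous relation
\[
(1-y)F_1'(y)=2sF_1(y)+\frac{(1-s)\kappa}{\frac N2+1}F_2(y).
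\]
As $F_2(y)\le F_{1+s}(r_*^2/\rho^2)$, the bracket in \eqref{Pe} is nonnegative.
\end{proof}

\begin{lemma}\label{lem:in}
Assume that $r_*>0$, and let $z_*=z_{2\kappa}+e$. Then $\bar z_*\ge0$ on $(0,r_*)$. Moreover, $\B_2(Yz_*,y)\ge0$ for every nonnegative $y\in X$ supported in $[0,r_*)$.
\end{lemma}

\begin{proof}
We have $\bar z_{2\kappa}=Nu-2s\bar u$. On the core, $\bar e_1=2s(\bar u-t_*)$, so
\[
\bar z_*=Nu-2st_*+\bar e_2+\bar e_3\ge0 .
\]
Next, $Yz_{2\kappa}=r|u'|-2sn/v$ and $Ye_1=2s\min\{n,n_*\}/v$. Thus
\[
Yz_*=r_*|u'|+y_0+Ye_3,\qquad y_0=(r-r_*)_+|u'|-2s\,\frac{(n-n_*)_+}{v}.
\]

The function $\Ds e_3$ is constant in $B_{r_*}$ \cite{Getoor}. The function $Y^{-1}y$ is supported in that ball and has integral zero. So $\E_2(Ye_3,y)=\E(e_3,Y^{-1}y)=0$. Since $Ye_3\ge0$ and $g'(u)\le0$ on the core, we get $\B_2(Ye_3,y)\ge0$.

Since $\B_1(|u'|,y)=0$, Lemma \ref{lem:kernel}(iii) gives
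\[
\B_2(r_*|u'|,y)\ge\iint_{r<r_*<\rho}r_*(K_1-K_2)(r,\rho)\,y(r)|u'(\rho)|\,dv(r)\,dv(\rho).
\]
The function $y_0$ vanishes on the core. For $r<r_*$, Fubini's theorem and \eqref{K12} give
\begin{align*}
\int K_2(r,\rho)y_0(\rho)\,dv(\rho)
&=\int_{r_*}^\infty\Big[(\rho-r_*)K_2(r,\rho)-2s\rho\int_\rho^\infty K_2(r,\sigma)\frac{d\sigma}\sigma\Big]|u'(\rho)|\,dv(\rho)\\
&=\int_{r_*}^\infty(rK_1-r_*K_2)(r,\rho)\,|u'(\rho)|\,dv(\rho).
\end{align*}
Since $\B_2(y_0,y)=-\iint K_2\,y_0\,y\,dv\,dv$, we conclude that
\[
\B_2(r_*|u'|+y_0,y)\ge\iint_{r<r_*<\rho}(r_*-r)K_1(r,\rho)\,y(r)|u'(\rho)|\,dv(r)\,dv(\rho)\ge0 .\qedhere
\]
\end{proof}

Now define $z=z_\beta+e$. By \eqref{me},
\begin{equation}\label{mz}
m_z=(\beta-\Theta)m\qquad\text{for }r\ge r_* .
\end{equation}
In particular, $z\in X_0$.

\begin{proposition}\label{prop:super}
We have $Tz\ge0$. For every nonnegative $a\in X$,
\begin{equation}\label{super}
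\C(Tz,a)\ge\int_{r_0}^\infty|h_\beta(u)|\,a\,dv .
\end{equation}
\end{proposition}

\begin{proof}
By density it suffices to prove \eqref{super} for $a\in C_c^\infty(0,\infty)$. Write $w=ku-a$ as in \eqref{Tinv}, so that $\C(Tz,a)=\Bt(z,w)$.

This functional of $a$ has a locally integrable density on $(0,\infty)$. Indeed, for each $\varepsilon>0$ the map $a\mapsto ku$ is bounded from $L^2((\varepsilon,\infty),dv)$ to $H^1$. Also, away from the origin, $e_1+e_2$ is continuous and piecewise $C^{1,s}$. So the second differences of $e$ with step $h$ are $O(|h|^{1+s})$ in $L^1_{\rm loc}$. Since $1+s>2s$, it follows that $Lz\in L^1_{\rm loc}(0,\infty)$. It is therefore enough to treat the three cases below.

\smallskip
{\bf Case 1.} \emph{$a$ is supported in $(r_0,\infty)$.} Then $w=-a$. By Lemma \ref{lem:out} and \eqref{hsign},
\[
\Bt(z,w)=\int\big(\K e-h_\beta(u)\big)a\,dv\ge\int|h_\beta(u)|\,a\,dv .
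\]

{\bf Case 2.} \emph{$a$ is supported in $(0,r_*)$.} Then $\bar w=k\bar u\ge0$ and $Yw=k(\bar u-u)+a\ge0$, and both are supported in $[0,r_*)$. By \eqref{Buw} and $(g_3)$, $\Bt(u,w)=0$. Since $z=z_*+(\beta-2\kappa)u$, formula \eqref{core} and Lemma \ref{lem:in} give $\Bt(z,w)=\Bt(z_*,w)\ge0$.

\smallskip
{\bf Case 3.} \emph{$a$ is supported in $(r_*,r_0)$.} Then $k$ equals a constant $k_0\ge0$ near $[0,r_*]$. We have $w=k_0u-\phi$, with $\phi\ge0$ supported in $(r_*,\infty)$. By Lemma \ref{lem:out}, \eqref{Lz}, \eqref{parts} and \eqref{me},
\[
\B(e,w)=k_0\B(e,u)+\int\phi\,\K e\,dv\ge k_0\Big(Nn_*g(t_*)+\int_{t_*}^Mm_e\,t|g''|\,dt\Big).
\]
The last integral cancels against the part of the integral in \eqref{Bt} over the core. Thus
\begin{equation}\label{Be}
\Bt(e,w)\ge Nk_0n_*g(t_*)-Nn_*\int_{t_0}^{t_*}k\,tg''_-\,dt .
\end{equation}
Next, $\B(z_\beta,w)=\int_{t_0}^Mkm\,h_\beta'\,dt$ by \eqref{parts}, and $m_{z_\beta}=\beta m-Nn$. Hence
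\begin{equation}\label{Bz}
\Bt(z_\beta,w)=\int_{t_0}^Mk\,\big[m(2sg'-\beta tg''_+)+Nn\,tg''_-\big]\,dt .
\end{equation}
On the core, we use $m=n+vt$ and $dn/dt=-v$ to write the bracket as
\[
2smg'-Nn\,tg''=2nh_\kappa'-2s\frac{d}{dt}(n\,tg').
\]
The function $n\,tg'$ vanishes at $t_*$ and at $M$. By Lemma \ref{lem:h}(iii), the core therefore contributes at least $-2sk_0n_*g(t_*)$ to \eqref{Bz}. Adding \eqref{Be} and \eqref{Bz}, and using \eqref{hsign}, we obtain
\[
\Bt(z,w)\ge2\kappa k_0n_*g(t_*)+\int_{t_0}^{t_*}k\,\big[m(2sg'-\beta tg''_+)+N(n-n_*)\,tg''_-\big]\,dt\ge0 .
\]
This proves \eqref{super}.

It remains to show that $Tz\ge0$. By \eqref{mz}, $Tz=(\theta-\Theta)u$ on $(r_*,r_0)$ and $Tz=(\theta-\Theta(r_0))u$ on $(r_0,\infty)$. Both are nonnegative by Proposition \ref{prop:theta}. So $a=(Tz)_-$ is supported in $[0,r_*]$, and so is $T^{-1}a$. By \eqref{super} and Lemma \ref{lem:BD}(i),
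\[
0\le\C(Tz,a)=\C((Tz)_+,a)-\C(a,a)\le-\C(a,a).
\]
By \eqref{corepos}, $a=0$.
\end{proof}

\subsection{Non-degeneracy in the radial sector}

\begin{proposition}\label{prop:rad}
We have $\B(w,w)>0$ for every $w\in X_0\setminus\{0\}$.
\end{proposition}

\begin{proof}
Since $\B(w,w)\ge\Bt(w,w)$, it suffices to show that
\[
\mu=\inf\{\C(a,a):a\in X,\ \langle a,a\rangle=1\}
\]
is positive. Suppose that $\mu\le0$. Recall that $\C$ is the square of an equivalent norm plus a weakly continuous form, and that it is bounded below in $L^2$. So a minimizing sequence is bounded in $X$, and a weak limit $a$ of it is nonzero. It satisfies $\C(a,a)\le\mu\le\mu\langle a,a\rangle$. Hence $a$, once normalized, is a minimizer. By Lemma \ref{lem:BD}(i) we may take $a\ge0$. It satisfies $\C(a,\cdot)=\mu\langle a,\cdot\rangle$.

Proposition \ref{prop:super} gives
\[
0\ge\mu\langle a,Tz\rangle=\C(Tz,a)\ge\int_{r_0}^\infty|h_\beta(u)|\,a\,dv .
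\]
By \eqref{hsign}, $a=0$ on $(r_b,\infty)$. Choose a nonzero $\tilde a\ge0$ in $C_c^\infty(r_b,\infty)$. Then $\C(a,\tilde a)=\mu\langle a,\tilde a\rangle=0$, which contradicts Lemma \ref{lem:BD}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
The space $X_0$ has codimension one in $X$. By Proposition \ref{prop:rad}, $L$ has at most one nonpositive radial eigenvalue, counted with multiplicity. By \eqref{Poh}, it has a negative one. Lemma \ref{lem:nonrad} completes the proof.
\end{proof}

\begin{remark}
The proof uses $(g_1)$--$(g_3)$ only on $(0,M]$. The function $H_{f,\lambda}=g/Q$ of \cite{LS} equals $1/(\eta-1)$. Thus, for $N\ge2$, the non-degeneracy criterion of \cite{LS}, that $H_{f,\lambda}$ increase on $(0,M)$, itself implies that the Morse index is one.
\end{remark}

\section{Uniqueness of the positive solution: proof of Theorem \ref{thm:unique}}\label{sec:unique}

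\subsection{Necessary conditions and a coercive functional}

If a solution exists, then $G$ is positive somewhere by \eqref{Poh}. Suppose that $c=\infty$ and $\lim_{t\to\infty}\eta(t)\ge p_s$. Then $h_\kappa=\kappa g(p_s-\eta)\le0$ on $(b,\infty)$, and $h_\kappa<0$ on $(0,b)$. Since $(NG-\kappa tg)'=h_\kappa$, we get $NG-\kappa tg<0$ on $(0,\infty)$. By \eqref{Poh}, a solution would satisfy $\int(NG(u)-\kappa ug(u))\,dv=0$, so none exists.

From now on we assume that $G(\xi)>0$ for some $\xi\in(b,c)$, and that either $c<\infty$ or $\lim\eta<p_s$. We extend $g$ by $-\lambda t$ for $t<0$. If $c<\infty$, we replace $g$ on $(c,\infty)$ by $g'(c)(t-c)\le0$. This does not change the solutions of \eqref{P}, because $g$ is positive at the maximum of a solution. If $c=\infty$, then $g'\ge0$ on $(b,\infty)$, since otherwise $(g_2)$ and $(g_3)$ would force $g$ to vanish again. In both cases $f(t)=g(t)+\lambda t$ satisfies
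\begin{equation}\label{growth}
f\in C^1(\R),\qquad f=0\ \text{ on }(-\infty,0],\qquad|f'(t)|\le C(1+|t|^{p-1})
\end{equation}
for some $p\in(1,p_s)$.

Fix $\gamma>N/(N-2s)$, and define the $C^2$ functional
\[
\F(w)=\frac1{2\gamma}\E(w,w)^\gamma-\int G(w)\,dv,\qquad w\in X .
\]
Let $\Omega=\{w\in X:\F(w)<0\}$.

\begin{lemma}\label{lem:PS}
The functional $\F$ is bounded below and satisfies the Palais--Smale condition at negative levels. Its critical points in $\Omega$ correspond bijectively, by dilation, to the radial solutions of \eqref{P}. At each of them, $\F''$ is coercive.
\end{lemma}

\begin{proof}
By \eqref{growth}, $G(t)\le-\lambda t^2/4+C|t|^{p_s+1}$. The Sobolev inequality gives
\[
\F(w)\ge\frac1{2\gamma}\E(w,w)^\gamma-C\E(w,w)^{N/(N-2s)}+\frac\lambda4\langle w,w\rangle .
\]
So $\F$ is bounded below and has bounded sublevel sets. For a Palais--Smale sequence $w_j$ at a negative level, we may assume that $\E(w_j,w_j)^{\gamma-1}\to\alpha$, and $\alpha>0$ by the same inequality. Then $(\alpha\Ds+\lambda)w_j-f(w_j)\to0$ in $H^{-s}$. For $N\ge2$, the embedding $X\subset L^{p+1}$ is compact \cite{Lions}. Since $f'(0)=0$, a subsequence of $f(w_j)$ converges in $H^{-s}$, and then the corresponding subsequence of $w_j$ converges in $X$.

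A nonzero critical point has the form $\tilde u=u(\cdot/\ell)$, where $\ell^{2s}=\E(\tilde u,\tilde u)^{\gamma-1}$ and $u\in X$ is a weak solution of $\Ds u=g(u)$. Testing with $u_-$ gives $u\ge0$. By the usual subcritical bootstrap, $u$ is bounded, continuous and tends to zero. By the strong maximum principle, it is positive. So $u$ solves \eqref{P}. Conversely, let $u$ be a radial solution. Since $\kappa(\gamma-1)>s$, exactly one $\ell>0$ makes $\tilde u=u(\cdot/\ell)$ a critical point. By \eqref{Poh},
\[
\F(\tilde u)=\ell^N\E(u,u)\Big(\frac1{2\gamma}-\frac\kappa N\Big)<0 .
\]

For $w\in X$ and $\tilde w=w(\cdot/\ell)$,
\[
\ell^{-N}\F''(\tilde u)[\tilde w,\tilde w]=\B(w,w)+2(\gamma-1)\frac{\E(u,w)^2}{\E(u,u)} .
\]
Since $\B(z_0,z_0)<0$, we can write $w=\sigma z_0+w_1$ with $\B(z_0,w_1)=0$. By \eqref{Lz} and the equation, $2s\E(u,w_1)=\B(z_0,w_1)=0$. By \eqref{Poh}, the right side above equals
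\[
\B(w_1,w_1)+2\kappa\big(\kappa(\gamma-1)-s\big)\sigma^2\E(u,u).
\]
If $w_1\ne0$, then $\B(w_1,w_1)>0$. Otherwise $\B$ would be nonpositive on the plane spanned by $z_0$ and $w_1$, contrary to Proposition \ref{prop:rad}. So $\F''(\tilde u)$ is positive. It is a weakly continuous perturbation of a coercive form, and hence is coercive.
\end{proof}

\subsection{Connectedness of the negative set}

\begin{lemma}\label{lem:conn}
The open set $\Omega$ is nonempty and connected.
\end{lemma}

\begin{proof}
Let $\Omega'=\{w\in X:\int G(w)\,dv>0\}$, an open set containing $\Omega$. Let $D$ be the set of radial functions in $C_c^\infty(\R^N)$ that equal $\xi$ near the origin. It is convex, and it is dense in $X$ because $N>2s$. For $w\in D$ and $\alpha\ge0$, put
\[
w^\alpha(r)=w\big((r^N-\alpha)_+^{1/N}\big).
\]
This depends continuously on $\alpha$ in $X$, and
\[
\int G(w^\alpha)\,dv=\int G(w)\,dv+\alpha G(\xi).
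\]
In particular, $\Omega'$ is nonempty. Each point of $\Omega'$ can be joined to $D\cap\Omega'$ by a segment in $\Omega'$. Given $w_0,w_1\in D\cap\Omega'$, join $w_i$ to $w_i^\alpha$ by increasing $\alpha$. For large $\alpha$, the path $((1-\tau)w_0+\tau w_1)^\alpha$, $0\le\tau\le1$, lies in $\Omega'$. Thus $\Omega'$ is path connected.

Finally,
\[
\ell^{-N}\F(w(\cdot/\ell))=\frac{\ell^{2\kappa\gamma-N}}{2\gamma}\E(w,w)^\gamma-\int G(w)\,dv,\qquad 2\kappa\gamma>N .
\]
So dilations with $\ell\le1$ preserve $\Omega$, and for small $\ell$ they move any compact subset of $\Omega'$ into $\Omega$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}

\begin{proof}
The negative gradient flow of $\F$ exists for all positive times and preserves $\Omega$. By Lemma \ref{lem:PS}, each trajectory in $\Omega$ accumulates at a critical point in $\Omega$. The Hessian there is coercive, so the critical point is asymptotically stable and the whole trajectory converges to it. The basins of attraction are therefore disjoint open sets which cover $\Omega$. By Lemma \ref{lem:conn}, there is exactly one. Hence \eqref{P} has exactly one radial solution. By Proposition \ref{prop:basic}, every solution is a translate of it.
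\end{proof}

\section{Applications: proof of Theorems \ref{thm:double} and \ref{thm:focus}}\label{sec:ex}

In both theorems, if $g\le0$ everywhere then there is no solution, since $g$ must be positive at the maximum of a solution. We may therefore assume that $g$ is positive somewhere.

\begin{proof}[Proof of Theorem \ref{thm:double}]
The function $g(t)/t=t^{p-1}-t^{q-1}-\lambda$ first increases and then decreases. It has two simple zeros $b<c$ and increases on $(0,b]$. This gives $(g_1)$ and the first part of $(g_2)$.

For $\sigma\in\R$, the function $tg'-\sigma g$ is a nontrivial combination of three powers. By Descartes' rule, it has at most two positive zeros, counted with multiplicity. It is positive at $b$ and negative at $c$, so it has exactly one zero in $(b,c)$. Thus $\eta$ is injective on $(b,c)$. Since $\eta(b+)=+\infty$, it is decreasing.

The function $g''$ changes sign once, from positive to negative. If $t>b$ and $g'(t)<0$, then $g''$ is negative somewhere in $(b,t)$, because $g'(b)>0$. Hence $g''(t)<0$, and $(g_3)$ holds.

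Finally, $G$ is positive somewhere if and only if $\lambda<\lambda_*$. The result follows from Theorems \ref{thm:unique} and \ref{thm:nondeg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:focus}]
Let $\varphi(t)=f(t)/t$. Then $t\varphi'/\varphi=tf'/f-1$ is nonnegative and nonincreasing. So $\varphi$ is nondecreasing, and it is strictly increasing as long as it lies below its limit at infinity. Since $g$ is positive somewhere, $\lambda<\lim\varphi$. Thus $(g_1)$ holds with $c=\infty$, and $tg'\ge g$ everywhere. On $(b,\infty)$,
\[
\eta-1=\frac{t\varphi'}{\varphi}\cdot\frac{\varphi}{\varphi-\lambda}
\]
is a product of nonnegative nonincreasing functions. Hence $(g_2)$ holds. Also $g'>0$ on $(b,\infty)$, so $(g_3)$ is vacuous.

If $p_\infty>1$, then $\varphi\to\infty$ and $\eta\to p_\infty$. If $p_\infty=1$, then $\eta\to1$. Moreover, $G(t)\to\infty$ as $t\to\infty$. Theorems \ref{thm:unique} and \ref{thm:nondeg} now give the result.
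\end{proof}

\end{document}
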